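# Affine and non-affine pieces of a flag manifold

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Throughout, $G$ is a connected reductive group over an algebraically closed field $\mathbf k$, with flag manifold $\mathcal B$, Weyl group $W$ and relative position map $pos$. The paper [L21] compares two partitions of $\mathcal B$ indexed by $W$. The first comes from [L79], and its pieces are

(a) $Y_{s,w}=\{B\in\mathcal B;\ pos(B,sBs^{-1})=w\}$,

where $s$ lies in the set $G_*$ of regular semisimple elements. For the second we assume that

(b) $\mathbf k$ is an algebraic closure of $\mathbf F_q$, and $G$ has an $\mathbf F_q$-structure (not necessarily split) with Frobenius map $F$.

Its pieces are the varieties of [DL76],

(c) $X_w=\{B\in\mathcal B;\ pos(B,F(B))=w\}$.

By [L21, 4.1], $Y_{s,w}$ is affine if $w$ has minimal length in its conjugacy class. The same holds for $X_w$ and $F$-conjugacy classes [OR08], [He08], [BR08]. We study, for both partitions, when the hypothesis on $w$ can be dropped. (The finite quotient $U^F\backslash X_w$ used in [L21] is affine exactly when $X_w$ is.)

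**0.2.** Whether every $X_w$ is affine is a question going back to [DL76, 9.7], where this is proved for $q$ at least the Coxeter number. Haastert [Ha86] showed that $X_w$ is always quasi-affine. Orlik and Rapoport expected non-affine examples for small $q$, and proposed two candidates in type $G_2$ with $q=2$ [OR08, Remark 5.1]. More recently it has been asserted in [BHL26, Theorems 1.5, 1.6] that all $Y_{s,w}$ and all $X_w$ are affine. We show that both assertions are false, and we find the optimal form of the bound in [DL76].

For $h\ge2$ let $\gamma(h)$ be the diameter of a regular $h$-gon of side $1$:
$$\gamma(h)=\frac{\sin(\lfloor h/2\rfloor\pi/h)}{\sin(\pi/h)}=\begin{cases}1/\sin(\pi/h)&(h\text{ even}),\\ 1/(2\sin(\pi/2h))&(h\text{ odd}).\end{cases}$$
It is slightly larger than $h/\pi$.

**Theorem 0.3.** *Assume 0.1(b).*

*(a) If $q\ge\gamma(h)$ for the Coxeter number $h$ of each simple factor of $G$, then $X_w$ is affine for every $w\in W$.*

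*(b) Let $H$ be a simple adjoint group, split over $\mathbf F_q$, whose Coxeter number $h$ satisfies $q<\gamma(h)$. Let $G$ be the Weil restriction of $H$ from $\mathbf F_{q^n}$ to $\mathbf F_q$, with $n$ even and sufficiently large. Then some $X_w$ is not affine.*

Thus the bound in (a) is optimal for every $q$ and every Dynkin type. For $q=2,3,4,5$ it reads $h\le6,9,12,15$ respectively. In particular, the two candidates of [OR08] are affine. There are also non-affine examples for split groups, over every finite field.

**Corollary 0.4.** *Let $G=GL_N$ with its split $\mathbf F_q$-structure. If $N\le3q$, every $X_w$ is affine. If $N\ge26q(3+\lceil\log_2q\rceil)$, some $X_w$ is not affine.*

For the other partition the answer is as follows, in any characteristic.

**Theorem 0.5.** *Let $s\in G_*$. Then $Y_{s,w}$ is affine for every $w\in W$ if and only if*

*(i) every simple factor of $G$ has type $A_1$, $A_2$ or $B_2$, and*

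*(ii) $\alpha(s)\ne-1$ for every short root $\alpha$ of a factor of type $B_2$.*

*Otherwise some $Y_{s,w}$ contains a projective line.*

The roots here are those of the maximal torus containing $s$.

**0.6.** The conflict with [BHL26] can be checked by hand. Let $s=\mathrm{diag}(\lambda_1,\dots,\lambda_4)\in GL_4$ be regular and let $v=e_2+e_3+e_4$. Put
$$M_1=\langle sv-\lambda_1v\rangle,\qquad M_3=\langle e_1,v,sv\rangle.$$
Since $e_1,v,sv,s^2v$ is a basis, we have $sM_1\not\subset M_3$ and $M_1\not\subset sM_3$. Any plane $M_2$ between $M_1$ and $M_3$ contains a nonzero $x\in\langle e_1,v\rangle$, and $sx\in\lambda_1x+M_1$. Hence $M_2\cap sM_2$ is a line. So the flags $M_1\subset M_2\subset M_3$ form a projective line in $Y_{s,w}$, where $w$ is the transposition $(1\,4)$. In particular the boundary of a compactification of $Y_{s,w}$ cannot support an ample divisor, which is the assertion from which affineness is deduced in [BHL26].

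**0.7.** The proof of 0.3(a) in §1 refines the line bundle method of [DL76, §9]. The proof of 0.3(b) has two parts.

In §2 we construct families of pairs of Borel subgroups in a fixed relative position, along which orders of vanishing are multiplied by $\gamma(h)$. We use parametrizations of the kind introduced in [De85], [MR04].

In §3 we arrange these families in a cycle, over a ring defined by binomial exchange relations. This ring has the form of an upper bound in the sense of [BFZ05]. It is modelled on Speyer's example [Sp13], but our exponents are not skew-symmetrizable.

We do not determine the exact threshold among absolutely simple groups. In particular, we do not know whether the logarithm in 0.4 is needed.

**0.8.** Fix opposite Borel subgroups $B^\pm$, with unipotent radicals $U^\pm$ and intersection $T$. In the case 0.1(b) we take them $F$-stable. We identify $\mathcal B$ with $G/B^+$. For $i\in I$ we have the simple root $\alpha_i$, the simple reflection $\sigma_i$, the fundamental weight $\omega_i$ and the fundamental coweight $\omega_i^\vee$. We write $l$ for the length function and $\dot w$ for a representative of $w$.

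(a) If $l(ww')=l(w)+l(w')$, then $pos(B,B'')=ww'$ if and only if there is $B'$ with $pos(B,B')=w$ and $pos(B',B'')=w'$. This $B'$ is unique.

Suppose that the root system is irreducible, with Coxeter number $h>2$. Then $I$ is the disjoint union of two *colour classes* $J,J^c$, each indexing mutually orthogonal roots. Put $w_J=\prod_{i\in J}\sigma_i$. We use the following facts; see [Bo68, V, §6] and its exercises.

(b) Lengths add in any product $w_Jw_{J^c}w_J\cdots$ of at most $h$ factors.

(c) The Gram matrix of the unit vectors along the simple roots has least eigenvalue $1-\cos(\pi/h)$ and greatest eigenvalue $1+\cos(\pi/h)$. Both are simple. The first has an eigenvector with positive entries, and changing its signs on $J$ gives an eigenvector for the second.

## 1. Proof of Theorem 0.3(a)

**1.1.** The variety $X_w$ is unchanged by central isogenies, and is a product over the $F$-orbits of simple factors. So we may assume that $G$ is semisimple and simply connected, and that $F$ permutes its simple factors transitively.

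Let $V$ be the real span of the coroots. We write $f\le g$ if $g-f$ is a nonnegative combination of simple coroots. The map $F$ acts on $V$ as $q\delta$, where $\delta$ permutes the simple coroots. Fix a Euclidean norm $|\ |$ invariant under $W$ and $\delta$.

Choose a reduced expression $w=\sigma_{i_1}\cdots\sigma_{i_r}$. For $d\in\mathbf R^r$ define $f_0(d),\dots,f_r(d)\in V$ by

(a) $f_j(d)=\sigma_{i_j}f_{j-1}(d)-d_j\alpha_{i_j}^\vee$ for $1\le j\le r$, and $f_r(d)=Ff_0(d)$.

Eliminating $f_1,\dots,f_r$ gives

(b) $(w^{-1}-F)f_0(d)=\sum_jd_j\beta_j^\vee$,

where the $\beta_j=\sigma_{i_r}\cdots\sigma_{i_{j+1}}\alpha_{i_j}$ are distinct positive roots. Since $q>1$, the map $w^{-1}-F$ is invertible, so (a) has a unique solution. Consider the rational polyhedral cone
$$\mathcal C=\{d\in\mathbf R_{\ge0}^r;\ f_0(d)\ge0\}.$$
By (b), we have $f_0(d)\ne0$ for every nonzero $d\in\mathcal C$.

**1.2.** We show:

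(a) *If $\dim\mathcal C\le1$, then $X_w$ is affine.*

(The case $\mathcal C=0$ is a dual form of the criterion in [DL76, 9.6].)

Let $\bar X$ be the variety of all $(B_0,\dots,B_r)\in\mathcal B^{r+1}$ with $pos(B_{j-1},B_j)\in\{1,\sigma_{i_j}\}$ and $B_r=F(B_0)$. By [DL76, 9.11] it is smooth and projective, each $D_j=\{B_{j-1}=B_j\}$ is a divisor, and $X_w=\bar X-\bigcup_j D_j$.

For a weight $\lambda$, let $\mathcal L_j(\lambda)$ be the pullback under $B_j$ of the corresponding line bundle on $\mathcal B$. We normalize so that dominant weights give globally generated bundles. The standard relations are

(b) $\mathcal L_j(\lambda)\cong\mathcal L_{j-1}(\sigma_{i_j}\lambda)\otimes\mathcal O(\langle\lambda,\alpha^\vee_{i_j}\rangle D_j)$ and $\mathcal L_r(\lambda)\cong\mathcal L_0(F^*\lambda)$.

Solve these in $\mathrm{Pic}(\bar X)\otimes\mathbf Q$ by comparing with 1.1(a). For a suitable integer $m>0$ we obtain
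$$\mathcal L_0(m\omega_i)\cong\mathcal O(E_i),\qquad E_i=-m\sum_j\langle\omega_i,f_0(e_j)\rangle D_j,$$
where $e_j$ is the standard basis of $\mathbf R^r$. Hence the fractional ideal $\mathcal O+\sum_i\mathcal O(E_i)$ is globally generated.

Let $\pi:\tilde X\to\bar X$ be its normalized blow-up. On $\tilde X$ the ideal becomes $\mathcal O(\Delta)$, where $\Delta$ is an effective, globally generated, $\pi$-ample Cartier divisor. Thus $X'=\tilde X-\Delta$ is proper over an affine variety. Also $X_w$ is the complement in $X'$ of the effective Cartier divisor $\pi^*\sum_j D_j$. It is therefore enough to show that $X'$ contains no complete curve, for then $X'$ is finite over an affine variety.

Write $\mathcal C=\mathbf R_{\ge0}d^*$ with $d^*$ rational, possibly zero. Along a prime divisor of $X'$ each $\pi^*E_i$ has order $\le0$. This says that the vector of orders of the $\pi^*D_j$ lies in $\mathcal C$. Hence on $X'$ we have $\pi^*D_j=d_j^*E$ for a single effective $\mathbf Q$-Cartier divisor $E$.

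Suppose that $C\subset X'$ is a complete irreducible curve, and put $e=\deg_CE$. Define $\mu_j\in V$ by $\langle\lambda,\mu_j\rangle=\deg_C\pi^*\mathcal L_j(\lambda)$. By (b), $\mu_j=-ef_j(d^*)$.

Since $\Delta$ is $\pi$-ample and does not meet $C$, the image $\pi(C)$ is not a point. So some $\mu_j$ is nonzero, whence $ed^*\ne0$ and $\mu_0\ne0$. As $\mu_0\ge0$ and $f_0(d^*)\ge0$, we get $e<0$.

If $d_j^*>0$, it follows that $\pi(C)\subset D_j$, so $\mu_j=\mu_{j-1}$. If $d_j^*=0$, then $\mu_j=\sigma_{i_j}\mu_{j-1}$. Thus $|\mu_r|=|\mu_0|$, contradicting $\mu_r=F\mu_0$. This proves (a).

**1.3.** In this subsection the root system is irreducible.

(a) *If $0\le f\le g$, then $|f|\sin(\pi/h)\le|g|$. If $h>2$, equality holds for at most two pairs with $|g|=1$, and for these $g-f$ is supported on a colour class.*

This is a form of Wielandt's inequality. The function $|f|^2$ is strictly convex, so its maximum on the box $0\le f\le g$ is attained only at vertices. We may therefore assume that $f$ and $f'=g-f$ have disjoint supports in $I$. If one of them is zero, the assertion is clear.

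Otherwise put $\hat f=f/|f|$, $\hat f'=f'/|f'|$ and $c=\cos(\pi/h)$. In the basis of unit vectors along the simple coroots, $\hat f+\hat f'$ and $\hat f-\hat f'$ have the same sum of squares of coordinates. By 0.8(c),
$$(1-c)\,|\hat f-\hat f'|^2\le(1+c)\,|\hat f+\hat f'|^2,$$
that is, $(\hat f,\hat f')\ge-c$. Therefore
$$|g|^2\ge(1-c^2)|f|^2+(|f'|-c|f|)^2.$$
Equality in (a) forces $|f'|=c|f|$, and forces $\hat f\pm\hat f'$ to be the two eigenvectors in 0.8(c). So the support of $f'$ is a colour class, and this class determines the pair. This proves (a).

**1.4.** Let $h$ be even and $q\ge\gamma(h)$. Write $V=\bigoplus_{t\in\mathbf Z/n}V^t$ according to the simple factors, with $\delta V^{t+1}=V^t$. For $d\in\mathcal C$ put $f=f_0(d)$. By 1.1(b),

(a) $0\le Ff\le w^{-1}f$.

Applying 1.3 to the components gives $q|f^{t+1}|\le\gamma(h)|f^t|$ for all $t$. If $q>\gamma(h)$, then $f=0$, so $\mathcal C=0$.

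If $q=\gamma(h)$, then $h>2$, all the $|f^t|$ are equal, and equality holds in 1.3 for each $t$. Up to scaling, this leaves finitely many possibilities for $w^{-1}f-Ff=\sum_j d_j\beta_j^\vee$. Each is supported on mutually orthogonal simple coroots. Only simple $\beta_j$ can then occur, so each possibility determines $d$. Thus the convex cone $\mathcal C$ is a finite union of rays, and $\dim\mathcal C\le1$.

In both cases $X_w$ is affine by 1.2.

**1.5.** Let $h$ be odd. The simple factors have type $A_{h-1}$. Since $1/\gamma(h)$ is an algebraic integer, $q\ge\gamma(h)$ implies $q>\gamma(h)$. On $V^t=\{x\in\mathbf R^h;\ \sum x_a=0\}$ put
$$\|x\|=\max_S\frac{\sum_{a\in S}x_a}{\sin(|S|\pi/h)},$$
where $S$ runs over the proper nonempty subsets of $\{1,\dots,h\}$. This norm is invariant under permutations and under $x\mapsto-x$, hence under $W$ and diagram automorphisms. We show:

(a) *If $0\le x\le g$ and $\|g\|=1$, then $\|x\|\le\gamma(h)$.*

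Write $x=\sum_a p_a\alpha_a^\vee$. Then $0\le p_a\le\sin(a\pi/h)$. Given $S$, let $S'=\{a\in S;\ a<h,\ a+1\notin S\}$. We have
$$\sum_{a\in S}x_a\le\sum_{a\in S'}\sin(a\pi/h).$$
The set $S'$ has $m\le\min(|S|,h-|S|)$ elements, no two consecutive.

Among such sets of size $m$, the right side is largest for a progression of step $2$. Indeed, at a larger gap one of the two endpoints can be moved into the gap, towards $h/2$. For a progression starting at $a$ the sum is
$$\frac{\sin((a+m-1)\pi/h)}{\sin(\pi/h)}\,\sin(m\pi/h)\le\gamma(h)\sin(|S|\pi/h).$$
This proves (a).

Now 1.4(a) gives $q\|f^{t+1}\|\le\gamma(h)\|f^t\|$ for all $t$, so $\mathcal C=0$. Theorem 0.3(a) is proved.

## 2. A family of pairs of Borel subgroups

**2.1.** In this section the group is a simple adjoint group $H$ with $h\ge3$. Put $k=\lfloor h/2\rfloor$ and $\gamma=\gamma(h)$. Note that $k+2\le h$.

For a colour class $J$ let $u_J=w_Jw_{J^c}w_J\cdots$ ($k$ factors), and let $w_{J'}$ be the last factor. Then $J''=J$ and $u_{J'}=u_J^{-1}$. For $i\in J$ and $j\in J'$ put
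$$m_{ij}=-\langle\alpha_i,u_J\omega_j^\vee\rangle.$$
This lies in $\mathbf N$, since $u_J^{-1}\alpha_i<0$. We show:

(a) *There are real numbers $\kappa_i>0$ $(i\in I)$ such that $\sum_{j\in J'}m_{ij}\kappa_j=\gamma\kappa_i$ for both classes $J$ and all $i\in J$.*

Put $[a]=\sin(a\pi/h)/\sin(\pi/h)$. By 0.8(c) we can choose $\kappa_i>0$ with $-\sum_{j\ne i}\langle\alpha_i,\alpha_j^\vee\rangle\kappa_j=[2]\kappa_i$. Let $\zeta_J=\sum_{j\in J}\kappa_j\omega_j^\vee$. Then
$$w_J\zeta_J=-\zeta_J+[2]\zeta_{J^c},\qquad w_J\zeta_{J^c}=\zeta_{J^c}.$$
Induction on the number of factors gives $u_J\zeta_{J'}=-[k]\zeta_J+[k+1]\zeta_{J^c}$. Pairing with $\alpha_i$ proves (a), since $[k]=\gamma$.

**2.2.** Let $\varphi_i:SL_2\to H$ be the homomorphism attached to $\alpha_i$. There is a closed embedding
$$\mathbf b_J:(\mathbf P^1)^J\to\mathcal B,\qquad([p_i:p_i'])\mapsto\prod_{i\in J}\varphi_i\begin{pmatrix}p_i&*\\p_i'&*\end{pmatrix}B^+ .$$
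It is equivariant for $SL_2^J$. The points in relative position $\sigma_i$ $(i\in J)$ to a point of its image are obtained by changing the $i$-th coordinate.

For $x\in\mathbf k^J$ and $y\in\mathbf k^{J'}$ put
$$y^{(i)}=\prod_{j\in J'}y_j^{m_{ij}}\quad(i\in J),\qquad x^{(j)}=\prod_{i\in J}x_i^{m_{ji}}\quad(j\in J').$$
Let $v_J=w_{J^c}w_Jw_{J^c}\cdots$ ($k$ factors).

(a) *There is a morphism $g_J:\mathbf k^J\times\mathbf k^{J'}\to H$ such that*
$$pos\Big(\mathbf b_J([y^{(i)}:x_i]),\ g_J(x,y)\,\mathbf b_{J'}([x^{(j)}:y_j])\Big)=v_J$$
*whenever all the $x_i$ are nonzero or all the $y_j$ are nonzero.*

The proof is given in 2.3 and 2.4. Write $u=u_J$, $v=v_J$ and $\bar v=w_Jvw_{J'}$. Then
$$v=w_{J^c}(uw_{J'})=(w_Ju)w_{J'^c},\qquad\bar v=w_Jw_{J^c}u=uw_{J'^c}w_{J'}.$$
In these products lengths add, by 0.8(b), when each bracket is counted as one factor.

**2.3.** Let $\mathcal N=U^-\dot u\cap\dot uU^-$, an affine space. It maps isomorphically onto $B^-\dot uB^+/B^+$ and onto $B^+\backslash B^+\dot uB^-$. Hence $\mathcal R=\mathcal N\cap B^+\dot{\bar v}B^+$ is an open Richardson variety. By [Ri92] it is irreducible, of dimension $l(\bar v)-l(u)=|I|$. The torus $T$ acts on $\mathcal N$ and on $\mathcal R$ by $t*g=t^{-1}g\dot u^{-1}t\dot u$.

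For $z\in\mathbf k^I$ put $\epsilon_J(z)=\prod_{i\in J}\varphi_i\left(\begin{smallmatrix}1&0\\z_i&1\end{smallmatrix}\right)$. This lies in $B^+\dot w_JB^+$ if $z_i\ne0$ for all $i\in J$. Define morphisms $\phi,\psi:\mathbf k^I\to\mathcal N$ by
$$\phi(z)B^+=\epsilon_J(z)\epsilon_{J^c}(z)\dot uB^+,\qquad B^+\psi(z)=B^+\dot u\,\epsilon_{J'^c}(z)\epsilon_{J'}(z).$$
By 0.8(a), both map $(\mathbf k^*)^I$ injectively into $\mathcal R$. Moreover
$$t*\phi(z)=\phi\big((\alpha_i(t)z_i)\big),\qquad t*\psi(z)=\psi\big(((u\alpha_i)(t)z_i)\big).$$
So both images of $(\mathbf k^*)^I$ are dense $T$-orbits in $\mathcal R$, and they coincide. Hence there is $c\in(\mathbf k^*)^I$ with

(a) $\phi\big((\alpha_i(t))\big)=\psi\big((c_i\,(u\alpha_i)(t))\big)$ for all $t\in T$.

Take $t=\prod_{i\in J}\omega_i^\vee(x_i)\prod_{j\in J'}(u\omega_j^\vee)(y_j)$, where all $x_i,y_j$ are nonzero. Then (a) reads $\phi(z)=\psi(z')$, where

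(b) $z_i=x_i/y^{(i)}$ for $i\in J$, and $z_i$ is a Laurent monomial in $y$ for $i\notin J$;

(c) $z'_j=c_jy_j/x^{(j)}$ for $j\in J'$, and $z'_j/c_j$ is a Laurent monomial in $x$ for $j\notin J'$.

Let $O_x$ be the open set of $\mathbf k^J\times\mathbf k^{J'}$ where all $x_i\ne0$, and $O_y$ the open set where all $y_j\ne0$. The morphisms $\phi(z)$ on $O_y$ and $\psi(z')$ on $O_x$ glue. The complement of $O_x\cup O_y$ has codimension $2$, and $\mathcal N$ is affine. So they extend to a morphism $g:\mathbf k^J\times\mathbf k^{J'}\to\mathcal N$.

**2.4.** On $O_x\cup O_y$ put
$$B_1=\mathbf b_J([y^{(i)}:x_i]),\qquad B_2=g\,\mathbf b_{J'}([x^{(j)}:-c_jy_j]).$$
On $O_y$ we have $B_1=\epsilon_J(z)B^+$, and we put
$$B_2^*=\epsilon_J(z)\epsilon_{J^c}(z)\dot u\dot w_{J'}B^+.$$
On $O_x$ we have $B_2=g\epsilon_{J'}(z')^{-1}B^+$, and we put
$$B_1^*=g\epsilon_{J'}(z')^{-1}\epsilon_{J'^c}(z')^{-1}\dot u^{-1}\dot w_JB^+.$$
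On $O_y$ the $z_i$ with $i\notin J$ do not vanish, so $pos(B_1,B_2^*)=v$ on all of $O_y$. Likewise $pos(B_1^*,B_2)=v$ on all of $O_x$.

On $O_x\cap O_y$ consider the two sequences
$$B^+,\ B_1,\ B_2^*,\ gB^+\qquad\text{and}\qquad B^+,\ B_1^*,\ B_2,\ gB^+.$$
Both have successive relative positions $w_J,v,w_{J'}$. For the first we use $g=\phi(z)$, and for the second $g=\psi(z')$. By 0.8(a) the two sequences are equal.

By density, $B_2=B_2^*$ on $O_y$ and $B_1=B_1^*$ on $O_x$. Thus $pos(B_1,B_2)=v$ on $O_x\cup O_y$. We remove the constants $-c_j$ by multiplying $g$ on the right by a fixed element of $T$. This proves 2.2(a).

## 3. Proof of Theorem 0.3(b) and Corollary 0.4

**3.1.** Let $H$ be as in 0.3(b), with Frobenius map $F_0$. We keep the notation of §2 and take the $\varphi_i$ to be defined over $\mathbf F_q$. Let $n\ge6$ be even. Then $G=H^{\mathbf Z/n}$, and $F$ sends $(g_t)$ to $(F_0(g_{t+1}))$.

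Choose colour classes $J_t$ $(t\in\mathbf Z/n)$ with $J_{t+1}=J_t'$. We shall prove that $X_w$ is not affine for $w=(v_{J_t})_t$, when $n$ is large.

Let $L$ be the ring of Laurent polynomials over $\mathbf k$ in variables $a_{t,i}$, where $t\in\mathbf Z/n$ and $i\in J_t$. Define monomials $a_{t,i}^\pm=\prod_{j\in J_t'}a_{t\pm1,j}^{m_{ij}}$; they are nonconstant by 2.1(a). Define $b_{t,i}\in L$ by

(a) $a_{t,i}^q\,b_{t,i}=(a_{t,i}^+)^{q^2}-a_{t,i}^-$.

Let $A\subset L$ be the $\mathbf k$-algebra generated by all $a_{t,i}$ and $b_{t,i}$. Let $A_t$ be obtained from $A$ by inverting all $a_{r,j}$ with $r\ne t$. If $L_t$ is the ring of Laurent polynomials in these inverted variables, then
$$A_t=L_t[a_{t,i},b_{t,i};\ i\in J_t].$$
Put $Z=\operatorname{Spec}A$ and $\Omega=\bigcup_t\operatorname{Spec}A_t$, an open subset of $Z$. The ring of regular functions on $\Omega$ is $R=\bigcap_tA_t$. In 3.2 and 3.3 we prove:

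(b) *For large $n$, the $a_{t,i}$ generate a proper ideal of $R$.*

**3.2.** Put $\mu=q\gamma$ and $\nu=\gamma/q$. The hypothesis of 0.3(b) says that $\nu>1$. Choose $\rho$ with $1<\rho<\nu$, and set
$$\xi=\frac\rho\mu,\quad\eta=\frac\rho\nu,\quad c_+=\frac\xi{1+\xi\eta},\quad c_-=\frac\eta{1+\xi\eta},\quad\tau=\frac{1-\xi\eta}{1+\xi\eta}.$$
Then $0<\xi<\eta<1$. Also $c_++c_-<1$, because $(1-\xi)(1-\eta)>0$.

For $r\in\mathbf Z$ put $\tilde\theta_r=\xi^r$ if $r\ge0$, and $\tilde\theta_r=\eta^{-r}$ if $r\le0$. For $t\in\mathbf Z/n$ put $\theta_t=\sum_{r\equiv t}\tilde\theta_r>0$. The following identity is immediate for $\tilde\theta$, and follows for $\theta$ by summation:

(a) $\theta_t-c_+\theta_{t-1}-c_-\theta_{t+1}$ equals $\tau$ if $t=0$, and equals $0$ otherwise.

Put $\varepsilon=2\eta^{n-2}/(1-\eta^n)$. We take $n$ so large that

(b) $\rho(q^2+q^{-2})\varepsilon\le(\rho-1)\tau$.

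We have $\theta_2\le\xi^2+\varepsilon$ and $\theta_{-2}\le\eta^2+\varepsilon$. Furthermore
$$c_+\nu\eta^2+c_-\mu\xi^2=\rho(1-\tau),\qquad c_+\nu+c_-\mu\le\rho(q^{-2}+q^2).$$
Since $\mu\theta_1\ge\rho$ and $\nu\theta_{-1}\ge\rho$, it follows from (b) that

(c) $c_+\nu\theta_{-2}+c_-\mu\theta_2+\tau\le\rho\le\min(\mu\theta_1,\nu\theta_{-1})$.

**3.3.** For $r\in\mathbf Z/n$ let $\mathrm{val}_r$ be the monomial valuation on $L$ with
$$\mathrm{val}_r(a_{t,i})=\kappa_i\theta_{t-r}.$$
Its value on a nonzero Laurent polynomial is the least value of a monomial occurring in it. We show:

(a) *If $0\ne f\in A_t$, then $\mathrm{val}_t(f)\ge c_+\mathrm{val}_{t+1}(f)+c_-\mathrm{val}_{t-1}(f)$.*

The inequality is stable under products. By 3.2(a) it is an equality for monomials in $L_t$. Taking minima, it holds for every nonzero element of $L_t$. It also holds for $a_{t,i}$, again by 3.2(a).

Next consider $b_{t,i}$. By 2.1(a) and 3.1(a),
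$$\mathrm{val}_r(b_{t,i})=q\kappa_i\big(\min(\mu\theta_{t-r+1},\nu\theta_{t-r-1})-\theta_{t-r}\big).$$
In particular
$$\mathrm{val}_{t+1}(b_{t,i})\le q\kappa_i(\nu\theta_{-2}-\theta_{-1}),\qquad\mathrm{val}_{t-1}(b_{t,i})\le q\kappa_i(\mu\theta_2-\theta_1).$$
So 3.2(a) and 3.2(c) give the inequality for $b_{t,i}$.

Since $a_{t,i}^qb_{t,i}\in L_t$, any $f\in A_t$ is a finite sum of terms
$$f_{e,e'}\prod_{i\in J_t}a_{t,i}^{e_i}b_{t,i}^{e_i'},$$
where $f_{e,e'}\in L_t$, and $e_i<q$ whenever $e_i'>0$. Such a term is homogeneous of degree $e_i-qe_i'$ in $a_{t,i}$, and this degree determines $(e_i,e_i')$. Distinct terms therefore have no monomial in common. So each $\mathrm{val}_r(f)$ is the minimum of $\mathrm{val}_r$ over the terms. The inequality holds for each term, hence for $f$. This proves (a).

Now let $0\ne f\in R$ and put $m=\min_t\mathrm{val}_t(f)$. Since $f$ lies in every $A_t$, (a) gives $m\ge(c_++c_-)m$. Thus $m\ge0$. Hence $\mathrm{val}_0$ is nonnegative on $R$ and positive on every $a_{t,i}$. This proves 3.1(b).

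**3.4.** Fix $t$. At each point of $\Omega$, either all the $a_{t,i}$ or all the $a_{t+1,j}$ are nonzero. So we have a morphism from $\Omega$ to the flag manifold of $H$,
$$B_t=\mathbf b_{J_t}\big([(a_{t,i}^+)^q:a_{t,i}]\big).$$
Apply 2.2(a) with $J=J_t$, $x_i=a_{t,i}$ and $y_j=a_{t+1,j}^q$. We obtain a morphism $g_t':Z\to H$ such that
$$pos\big(B_t,\ g_t'\,\mathbf b_{J_{t+1}}([a_{t+1,j}^-:a_{t+1,j}^q])\big)=v_{J_t}\quad\text{on }\Omega.$$
On the other hand, 3.1(a) gives
$$\mathbf b_{J_{t+1}}([a_{t+1,j}^-:a_{t+1,j}^q])=\prod_{j\in J_{t+1}}\varphi_j\begin{pmatrix}1&-b_{t+1,j}\\0&1\end{pmatrix}F_0(B_{t+1}).$$
Put $B=(B_t)_t$. We have shown:

(a) *There is a morphism $g:Z\to G$ such that $pos(B,gF(B))=w$ on $\Omega$.*

It is essential that $g$ is defined on all of $Z$.

**3.5.** Let
$$\tilde Z=\{(z,x)\in Z\times G;\ x^{-1}F(x)=g(z)\}.$$
By Lang's theorem, $\tilde Z\to Z$ is finite, étale and surjective. Let $\tilde\Omega$ be the inverse image of $\Omega$. By flat base change, its ring of regular functions is $\tilde R=R\otimes_A\mathcal O(\tilde Z)$, which is faithfully flat over $R$. By 3.4(a), the map $(z,x)\mapsto xB(z)$ is a morphism $\tilde\Omega\to X_w$.

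Assume that $X_w$ is affine. Choose $i\in J_0$, and let $\sigma\in W$ be the simple reflection $\sigma_i$ in the factor indexed by $0$. The pairs $(B',B'')$ with $B'\in X_w$ and $pos(B',B'')=\sigma$ form a torsor under a line bundle on $X_w$. Since $X_w$ is affine, this torsor has a section $B'\mapsto\Sigma(B')$.

Then $x^{-1}\Sigma(xB(z))$ is in relative position $\sigma$ to $B(z)$. By 2.2 it defines a morphism $\tilde\Omega\to\mathbf P^1$ which is nowhere equal to $[(a_{0,i}^+)^q:a_{0,i}]$. Its homogeneous coordinates $[f:f']$ can be normalized in a unique way so that
$$f'(a_{0,i}^+)^q-fa_{0,i}=1.$$
With this normalization $f,f'\in\tilde R$. By faithful flatness, $(a_{0,i}^+)^q$ and $a_{0,i}$ generate the unit ideal of $R$. This contradicts 3.1(b). Theorem 0.3(b) is proved.

**3.6.** We prove Corollary 0.4. If $2\le N\le3q$, then $\gamma(N)\le1/\sin(\pi/3q)\le q$, so 0.3(a) applies.

For the second assertion take $H=PGL_h$ with $h=13q$, and $n=6+2\lceil\log_2q\rceil$. Then $\nu>4$, and we can take $\rho=2$. This gives $\eta<1/2$, $\xi<1/8$, $\tau>15/17$ and $\varepsilon\le9\cdot2^{-n}$. The left side of 3.2(b) is at most $36q^22^{-n}\le36/64$, so 3.2(b) holds. Hence the variety $X_w$ of 3.1 is not affine.

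Let $M=\bigoplus_{t\in\mathbf Z/n}M_t$ with $M_t=\mathbf k^h$. Let $F$ map $M_{t+1}$ to $M_t$ by raising coordinates to the $q$-th power. This defines an $\mathbf F_q$-structure on $M$, hence a split structure on $GL(M)$. Concatenating flags of $M_1,\dots,M_n$ gives a closed embedding $\iota$ of the flag manifold of $H^n$ into that of $GL(M)$. We have
$$pos(\iota B,F(\iota B))=pos(B,F(B))\,c,$$
where $c\in S_{hn}$ is a fixed cyclic permutation of the $n$ blocks. So $X_w$ is closed in the variety $X_{wc}$ of $GL_{hn}$, and the latter is not affine.

For $N>hn$, concatenate further with a fixed rational flag of $\mathbf k^{N-hn}$. The corollary follows.

## 4. Proof of Theorem 0.5

**4.1.** The variety $Y_{s,w}$ is a product over the simple factors of $G$, and $Y_{s,1}\ne\emptyset$. So we may assume that $G$ is almost simple and simply connected, and that $s\in T$. We show:

(a) *If $G$ has rank at least $3$, or has type $G_2$, then some $Y_{s,w}$ contains a projective line.*

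There are positive roots $\beta_1,\beta_2$ and $\beta=\beta_1+\beta_2$, together with a simple root $\alpha$, which have the following properties:

- $\pm\beta_1,\pm\beta_2,\pm\beta$ form a closed subsystem of type $A_2$;
- $\alpha$ is orthogonal to $\beta$, and $\alpha\pm\beta$ are not roots;
- $\langle\alpha,\beta_1^\vee\rangle\ne0$.

Indeed, the Dynkin diagram contains one of $A_3,B_3,C_3,G_2$. In standard coordinates we take the following.

| type | $\alpha$ | $\beta_1$ | $\beta_2$ |
|---|---|---|---|
| $A_3$ | $e_2-e_3$ | $e_1-e_2$ | $e_2-e_4$ |
| $B_3$ | $e_3$ | $e_1-e_3$ | $e_2+e_3$ |
| $C_3$ | $2e_3$ | $e_1-e_3$ | $e_2+e_3$ |
| $G_2$ | short simple root | long simple root | $\beta_1+3\alpha$ |

Let $\iota:SL_3\to G$ correspond to $\beta_1,\beta_2$. Write $s=z\iota(s')$, where $z\in T$ is killed by $\beta_1$ and $\beta_2$, and $s'$ is diagonal with distinct eigenvalues. Choose $c\in\mathbf k^*$ with $\alpha(z\beta_1^\vee(c))=1$.

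With $a,b,e$ arbitrary, the matrices
$$\begin{pmatrix}0&0&1\\0&c^{-1}&e\\-c&a&b\end{pmatrix}=\begin{pmatrix}0&0&1\\0&1&0\\-1&0&0\end{pmatrix}\mathrm{diag}(c,c^{-1},1)\,u'\qquad(u'\text{ upper unitriangular})$$
have characteristic polynomial $\lambda^3-(c^{-1}+b)\lambda^2+(c+c^{-1}b-ae)\lambda-1$. So one of them is conjugate to $s'$.

Thus $s$ is conjugate to an element $\dot wu$ of the following kind. The element $\dot w$ represents the reflection $w$ in $\beta$, and it centralizes the rank one subgroup $G_\alpha$ generated by the root subgroups of $\pm\alpha$. The element $u=\iota(u')$ lies in the unipotent radical of the parabolic subgroup $G_\alpha B^+$.

For $x\in G_\alpha$ we then have $x^{-1}\dot wux\in\dot wU^+$. So the line $G_\alpha B^+/B^+$ lies in $Y_{\dot wu,w}\cong Y_{s,w}$. This proves (a).

**4.2.** Let $w_0$ be the longest element of $W$. The variety $Y_{s,w_0}$ is closed in the affine variety of pairs of opposite Borel subgroups, so it is affine. In types $A_1$ and $A_2$ every other element has minimal length in its conjugacy class, and [L21, 4.1] applies.

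In type $B_2$ the only elements not covered in this way are $w=w_0\sigma_i$ $(i\in I)$. Consider the parabolic subgroups $P$ of type $i$ such that $P$ and $sPs^{-1}$ are opposite. They form an affine variety, since this is closed in the variety of pairs of opposite parabolic subgroups. Over it, $Y_{s,w}\cup Y_{s,w_0}$ is a $\mathbf P^1$-bundle, in which $Y_{s,w}$ is closed. Hence:

(a) *$Y_{s,w_0\sigma_i}$ is affine unless it contains a fibre of this bundle.*

**4.3.** Take $G=Sp_4$, with form $(\ ,\ )$ and symplectic basis $e_1,f_1,e_2,f_2$. Let $s$ act on this basis with eigenvalues $a,a^{-1},b,b^{-1}$, which are distinct. The short roots take the values $(ab)^{\pm1}$ and $(a/b)^{\pm1}$ on $s$.

Suppose first that $P$ is the stabilizer of a line $\mathbf kv$, with $(v,sv)\ne0$. Put $K=\langle v,s^{-1}v\rangle^\perp$, a complement to $\mathbf kv$ in $v^\perp$. Then $s$ induces a symplectic automorphism $\bar s:K\to v^\perp/\mathbf kv\cong K$.

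If the fibre over $P$ lies in $Y_{s,w}$, then $M\cap sM\ne0$ for every Lagrangian plane $M\ni v$. This makes each line $M\cap K$ stable under $\bar s$, so $\bar s=\pm1$. Then $(s\mp1)K\subset\mathbf kv$, and $s$ has an eigenvalue $\pm1$. This is impossible, since $s$ is regular.

Suppose next that $P$ is the stabilizer of a Lagrangian plane $M$, with $M\cap sM=0$. The fibre over $P$ lies in $Y_{s,w}$ exactly when

(a) $(v,sv)=0$ for all $v\in M$.

By polarization, (a) implies that $M$ is stable under $s-s^{-1}$.

If $ab\ne-1$ and $a/b\ne-1$, then $s-s^{-1}$ has no common eigenvalue on $\langle e_1,f_1\rangle$ and $\langle e_2,f_2\rangle$. So $M$ is the sum of a line in each of these planes. By (a) both lines are $s$-stable, contradicting $M\cap sM=0$. In this case every $Y_{s,w}$ is affine, by 4.2.

In the remaining case we may assume that $ab=-1$. The plane $M=\langle e_1+e_2,\ f_1-f_2\rangle$ is Lagrangian, and $M\cap sM=0$ since $a\ne b$. For $v=x(e_1+e_2)+y(f_1-f_2)$ we have
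$$(v,sv)=xy(b-a)\big(1+(ab)^{-1}\big)=0.$$
So (a) holds, and $Y_{s,w}$ contains a projective line. Theorem 0.5 is proved.
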